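\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\ZZ{\mathbb Z}\def\CC{\mathbb C}\def\EE{\mathbb E}
\def\av#1{\langle#1\rangle}
\def\hh{\mathfrak h}\def\ps{\mathsf s}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\let\s=\sigma \let\b=\beta \let\l=\lambda \let\a=\alpha \let\g=\gamma
\let\e=\varepsilon \let\O=\Omega \let\o=\omega \let\t=\tau \let\dpr=\partial

\begin{document}
\title{Three or more weakly coupled Ising layers\\ have a first order phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ copies of the two-dimensional Ising model, coupled by a ferromagnetic
energy-energy interaction of strength $\l$ (the $N$-colour Ashkin--Teller model). We prove that,
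for every $N\ge3$ and every sufficiently small $\l>0$, the phase transition is of first order.
This was predicted in the 1980s, and it is false for $N=1,2$. In fermionic variables the system is
a lattice $O(N)$ Gross--Neveu model with a marginally relevant coupling, whose infrared behavior is
not accessible to perturbation theory. The proof does not follow the renormalization group flow.
It shows that a continuous transition would produce a unitary $SU(2)$ current algebra of level
strictly between $0$ and $2$, and that level $1$ is incompatible with the ferromagnetic nature of
the layers.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The model and the main results}

The critical point of the two-dimensional Ising model survives weak, even, finite range
perturbations acting inside the layer. When several layers interact, much more can happen. The
simplest example has $N$ spins $\s_v^1,\dots,\s_v^N\in\{\pm1\}$ at each site $v\in\ZZ^2$, and
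Hamiltonian
\begin{equation}\label{H}
H=-\sum_e\Big[\sum_{a=1}^N\e^a_e+\l\sum_{a<b}\e_e^a\e_e^b\Big],\qquad
\e^a_{\{v,v'\}}=\s^a_v\s^a_{v'},
\end{equation}
where $e$ runs over the nearest neighbor edges. We call the index $a$ the \emph{colour}.
Let $\av{\cdot}_\b$ be the infinite volume state with $+$ boundary conditions and $\mathcal P(\b)$
the pressure. Let $m(\b)=\av{\s_0^1}_\b$ and $\b_c=\inf\{\b:m(\b)>0\}$. For $0\le\l<1/N$,
\begin{equation}\label{bc}
\frac{\b_0}{1+(N-1)\l}\le\b_c\le\b_0,\qquad \b_0=\tfrac12\log(1+\sqrt2).
\end{equation}

For $N=2$ this is the Ashkin--Teller model. At small $\l$ its transition is continuous, with
exponents that depend on $\l$ \cite{Ma}. For $N\ge3$, renormalization group arguments predict that
any $\l>0$, however small, makes the transition discontinuous \cite{GW,Fr,Sh,Ca}. The effect is due
to fluctuations: mean field theory gives a continuous transition at small $\l$. Our main result
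confirms the prediction.

\begin{theorem}\label{main}
For every $N\ge3$ there is $\l_0>0$ such that, if $0<\l<\l_0$, the pressure is not differentiable
at $\b_c$. Moreover, for every colour $a$ and edge $e$,
$$\av{\e_e^a}_{\b_c}>\lim_{\b\uparrow\b_c}\av{\e^a_e}_\b .$$
\end{theorem}

The proof is organized around one number. The colours $1$ and $2$ define an integer valued height
function $h$. We show that, at every temperature, the Fourier transform of its covariance is
$(D_\infty+o(1))/|\mathbf p|^2$ at small momentum $\mathbf p$. We call $D_\infty=D_\infty(\b)\ge0$
the \emph{stiffness}. For decoupled critical layers it equals $1/\pi$. Theorem \ref{main} follows
by comparing two bounds.

\begin{theorem}\label{two}
Let $N\ge3$.
\begin{enumerate}
\item[(a)] As $\l\downarrow0$, \ $D_\infty(\b_c)\le\frac1\pi\big(1-\frac{4\b_0}{\pi}\l+o(\l)\big)$.
\item[(b)] If $\l>0$ is small and $\mathcal P$ is differentiable at $\b_c$, then
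$D_\infty(\b_c)\ge\frac1\pi$.
\end{enumerate}
\end{theorem}

Part (a) is a first order computation of a local quantity. Part (b) involves no expansion in $\l$.
If $D_\infty=0$, we show that $h$ is localized. It then has a quantized order parameter, which must
jump at $\b_c$. If $D_\infty>0$, we show that $2\pi D_\infty$ is the level of a unitary current
algebra, hence an integer. The value $1$ is excluded by a monodromy argument.

\subsection{Coupled layers, fermionic systems and a comparison with existing literature}

The nearest neighbor Ising model is a system of free fermions \cite{SML}, and its perturbations are
interacting fermions. For a single layer the interaction is irrelevant. This is the basis of the
work of Pinson and Spencer \cite{Sp}, and of the construction of the scaling limit of all the energy
correlations by Giuliani, Greenblatt and Mastropietro \cite{GGM}. Universality of the spin
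correlations has recently been announced in \cite{O1}. For two layers the interaction is marginal
and stays small at all scales \cite{Ma}. The authors of \cite{GGM} point to the wider problem of
classifying the critical theories near the Ising model. Theorem \ref{main} shows that, from three
layers on, an arbitrarily weak ferromagnetic coupling destroys the continuous transition.

Shankar \cite{Sh} identified the fermionic form of \eqref{H} with the $O(N)$ Gross--Neveu model
\cite{GN}, which is asymptotically free for $N\ge3$. The latent heat corresponds to the
condensate $\av{\bar\psi\psi}$, which vanishes to all orders in $\l$. Constructive methods control the ultraviolet regime of that model
\cite{GK,FMRS}. In the infrared, mass generation \cite{KMR} and chiral long range order \cite{FG}
are known for a large number of components and a fixed cutoff. The classical proofs of discontinuous
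transitions use a large parameter \cite{KS} or an exact solution \cite{DGHMT}, and neither is
available here. Exponential decay in the planar $O(n)$ spin models, which are also asymptotically
free, has been announced in \cite{O2}. We do not use that work.

Several ingredients of our proof have a history. Reflection positivity and Gaussian domination are
in the spirit of \cite{FILS}. Bounding a stiffness by a sum rule goes back to Kohn \cite{Ko}. The
quantization of the level is a standard tool in the physics of spin chains \cite{AH}. Harmonicity is
propagated by a Euclidean version of the Reeh--Schlieder argument \cite{RS}. The rigorous work closest
in method is that of Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM}, who deduce harmonicity of
six-vertex height correlations from the spectral measure of the transfer matrix. Their input is
rotation invariance, which rests on integrability. Ours is a light cone, obtained from diagonal
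reflections. The order parameter of a localized height function is that of \cite{AGL}.

Three natural questions remain open. We do not prove that the magnetization jumps, nor that the
correlation length is finite at $\b_c$. Since we argue by contradiction, we also obtain no lower
bound on the latent heat, which should be of size $e^{-c/\l}$.

Section \ref{s2} sets up the fermionic representation. Section \ref{s3} defines the stiffness and
proves Theorem \ref{two}(a). Sections \ref{s4} and \ref{s5} exclude $D_\infty=0$ and
$0<D_\infty<1/\pi$, respectively, at a continuous transition.

\section{The representation of the model in fermionic variables}\label{s2}

From now on $\l\ge0$ is small and $\b\in[\b_0/2,2\b_0]$. Sites are written $(x,t)$ or $z=x+it$, and
$t$ is called time. The weight of an edge is
$w(\e)=\exp(\b\sum_a\e^a+\b\l\sum_{a<b}\e^a\e^b)$. An observable is \emph{even} if it is invariant
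under the global flip of each colour.

We use the following consequences of the Griffiths inequalities \cite{FV}. The $+$ state is mixing
and invariant under lattice symmetries and colour permutations. For a spin monomial $\s_A$, the
number $\av{\s_A}_\b$ is nondecreasing in $\b$, is positive if $\s_A$ is even, and bounds
$|\av{\s_A}'|$ for every Gibbs state $\av\cdot'$ at the same $\b$. Given the other colours, each colour is
an Ising ferromagnet with couplings at most $\b(1+(N-1)\l)$. This gives \eqref{bc}, as well as
$\av{\s_0^1\s_0^2}_\b\le m(\b)$. We also use Lebowitz's inequality \cite{Le},
$$\av{\s_B}_\b-\av{\s_B}'\ge\big|\av{\s_A}_\b\av{\s_A\s_B}'-\av{\s_A}'\av{\s_A\s_B}_\b\big|.$$
By induction on the number of edge variables in a monomial, it implies:
\begin{equation}\label{leb}
\text{a Gibbs state that agrees with $\av\cdot_\b$ on all the $\e^a_e$ agrees with it on all even observables.}
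\end{equation}

\subsection{The transfer matrix and its symmetries}

Let $X^a_x,Y^a_x,Z^a_x$, $|x|\le L$, be Pauli matrices, with $Z^a_x$ the spin. Put
$\mu_x^a=\prod_{y\le x}X_y^a$, $P^a=\mu^a_L$, and
$$\g^a_{2x}=Z_x^a\mu^a_{x-1}\prod_{b<a}P^b,\qquad \g^a_{2x+1}=Y_x^a\mu^a_{x-1}\prod_{b<a}P^b .$$
These are anticommuting Majorana operators. The bilinears $b_j^a=i\g_j^a\g_{j+1}^a$ are
$b^a_{2x}=X_x^a$ and $b^a_{2x+1}=Z^a_xZ^a_{x+1}$. The transfer matrix of a strip with frozen
boundary columns is
$$T_L\propto V_h^{1/2}V_vV_h^{1/2},\qquad V_h=\prod_{-L\le x<L}w(Z_xZ_{x+1}),\qquad V_v=\prod_{|x|<L}R_x,$$
where $R_x$ has entries $w(\s_x\s_x')$. It is positive definite, because $w$ has positive Fourier
coefficients. We normalize it by $\|T_L\|=1$. By the Griffiths inequalities, the norm is attained at
the Perron vector $\O_L$ of the sector $Z^a_{\pm L}=1$.

Each factor of $T_L$ is a symmetric function of the involutions $b_j^1,\dots,b_j^N$, hence a
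function of their sum. It is therefore invariant under the action of $O(N)$ on the colour index of
$\g$. The state of $\O_L$ on the $\g_j^a$, $-2L<j\le2L$, is invariant too. Indeed, $\O_L$ is obtained
by iterating $T_L$ on the all plus vector, whose state is determined by $\sum_ab^a_{2x+1}=N$ for
all $x$.

Let $\mathfrak B$ be the algebra generated by $Z_x^a,\mu_x^a,P^a$, $x\in\ZZ$. The shift $\t$ and the
map $\a(A)=T_LAT_L^{-1}$, $L$ large, are automorphisms of $\mathfrak B$. We call $A$ \emph{local} if it
is a polynomial in the $X$'s and $Z$'s. In that case $(AT_L)(\s,\s')=F_A(\s,\s')T_L(\s,\s')$ for a local
function $F_A$ of two rows. Hence $\o(A)=\lim_L\av{\O_L,A\O_L}$ exists and equals $\av{F_A}_\b$.
Nonlocal monomials flip a boundary spin and have expectation zero.

On the GNS space $(\mathcal H,\O)$ of $\o$, set $TA\O=\a(A)\O$ and $UA\O=\t(A)\O$. Then $U$ is
unitary, $T$ is injective and $0\le T\le1$. We write $(e^{-E},e^{-ip})$ for the points of their joint
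spectrum. If $G$ is an observable in a slab $0\le t\le s$, then $[G]$ denotes $T^s$ with $G$
inserted. Operator inequalities in the strips pass to $\mathcal H$.

\subsection{The light cone}

\begin{lemma}\label{cone}
On the joint spectrum, $|\sin2p|\le\sinh2E$.
\end{lemma}

\begin{proof}
Let $\varrho_A$ be the spectral measure of $TU$ in the vector $A\O$. Suppose first that $A$ is local.
For $t\ge0$ we have $\av{A\O,T^tU^xA\O}=\av{F'\,\vartheta_{x,t}F}_\b$, where $F,F'$ are local
functions and $\vartheta$ denotes translation. The $+$ state is reflection positive in the line
$x+t=0$, as one sees by conditioning on the spins of that line. In the Hilbert space of this
reflection, $\vartheta_{1,1}$ is a self-adjoint contraction and $\vartheta_{-1,1}$ is a commuting
unitary. Thus, for a fixed large $t_0$ and every polynomial $Q$,
$$\int|z|^{t_0}|Q(z)|^2d\varrho_A=\av{F'\,Q(\vartheta_{1,1})\bar Q(\vartheta_{-1,1})\vartheta_{0,t_0}F}_\b
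\le C_A\sup_{[-1,1]}|Q|\,\sup_{|z|=1}|Q| .$$
Apply this to the powers of $Q$. At every $z\ne0$ in the support, $|Q(z)|^2$ is then at most the product of
the two suprema. By approximation we may take $Q(z)=\big(\frac{1-sz}{1+sz}\big)^{\pm i}$ with $s<1$.
This gives $|\arg\frac{1-sz}{1+sz}|\le\pi/4$, and so $2|\Im z|\le1-|z|^2$.

If $A$ is any monomial, then $A\t^x(A)$ is local and $A^*\a^t\t^y(A)$ is local and even. By mixing, the
moments of $\varrho_{A\t^x(A)}$ converge, as $x\to\infty$, to the squares of those of $\varrho_A$. The limit
is the image of $\varrho_A\otimes\varrho_A$ under multiplication. Hence $2|\Im z^2|\le1-|z|^4$ on
the support of $\varrho_A$.
\end{proof}

We shall work along sequences of scales $\ell=\ell_n\to\infty$, which are powers of $2$, and of
inverse temperatures $\b_n$. Limits are taken along a fixed free ultrafilter. A \emph{vector} is then a bounded
sequence $\Phi=(\Phi_n)$, with the limiting scalar product. Its energy is
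$$\hh(\Phi)=\sup_R\lim_n\av{\Phi_n,\min(\ell E,R)\Phi_n}.$$
Macroscopic translations are by dyadic multiples of $\ell$. The lemma bounds the distance of $p$ from
$\frac\pi2\ZZ$ by $CE$. Therefore
\begin{equation}\label{an}
\|(U^r-1)T^s\|\le C|r|/s\ \ (r\in4\ZZ),\qquad y\mapsto\lim_n\av{\Phi',U^{y\ell}T^{\epsilon\ell}\Phi}
\ \text{ is real analytic for }\epsilon>0 .
\end{equation}

\subsection{The currents and the height function}

Let $q_j=i\g_j^1\g_j^2$ and $S_x^3=\frac12(q_{2x+1}+q_{2x+2})$. Define $S^1$ and $S^2$ in the same
way from the pairs of colours $(3,1)$ and $(2,3)$. These operators generate the rotations of the first three
colours, and $[S^1_x,S^2_y]=i\delta_{xy}S_x^3$. We call the upper index the \emph{flavour}.

The insertion $S^c(x,t)$ is $S_x^c$ placed at time $t$. The insertion $I^3(x,t)$ replaces $R_x$, between
the rows $t$ and $t+1$, by $\frac12[R_x,q_{2x}]$; similarly for $I^1,I^2$. Since $S_x^3$ commutes with
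$V_h$ and $q_{2x}+q_{2x+1}$ commutes with $R_x$,
\begin{equation}\label{cons}
S^c(x,t+1)-S^c(x,t)=I^c(x+1,t)-I^c(x,t).
\end{equation}
For functions $F$ on the line and $f$ on the plane, we write $S^c(F)=\sum_xF(x/\ell)S_x^c$ and
$I^c(f)=\ell^{-1}\sum_zf(z/\ell)I^c(z)$.

\begin{lemma}\label{height}
The correlations of $S^3$ and $I^3$ are those of the horizontal and vertical increments of a random
function $h:\ZZ^2\to\ZZ$, defined up to a constant. It can be coupled with the colours $a\ge4$ and
either the spins $\s^3$ or the dual spins $\mu^3$. In a box, given $h$ and the colours $a\ge4$, the spins $\s^3$ form a
ferromagnet with $+$ boundary conditions, and the $\mu^3$ one with free boundary conditions.
\end{lemma}

\begin{proof}
Diagonalize the $q_j$. With suitable phases, $\frac12(b^1_j+b_j^2)$ exchanges $q_j$ and $q_{j+1}$ if they
differ, and vanishes otherwise. The all plus vector then has nonnegative entries. Fix the $\e^a$ with
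$a\ge3$, and let $w_\pm,w_0$ be the values of $w$ for $\e^1+\e^2=\pm2,0$. The nonzero entries of a
factor of $V_h$ are $w_0$ and $\frac12(w_+\pm w_-)$. Those of $R_x$ are twice these numbers, in
another order. They are positive, and they are multiplied by $e^{2\b}(1+O(\l))>1$ when $\e^3$ goes
from $-1$ to $1$. This proves the claim for $\s^3$. Kramers--Wannier duality gives it for $\mu^3$, and
\eqref{cons} says that the increments form a gradient.
\end{proof}

We denote expectations for $h$ by $\EE$. Next we need to exchange space and time. An \emph{insertion} is a
polynomial in the currents of one flavour, located in a rectangle, whose terms have degrees of equal parity.
We also allow odd or even functions of $\s^3$, or of $\mu^3$, in a rectangle that shares no row with a current of
flavour $1$ or $2$.

\begin{lemma}\label{rot}
The time ordered correlation of insertions in mutually nonadjacent rectangles is, up to a phase, an
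order-disorder correlation whose modulus is invariant under the symmetries of $\ZZ^2$. Even
insertions do not affect the phase. The law of $h$ is invariant under these symmetries.
\end{lemma}

\begin{proof}
Let $s=\s^1\s^2$. By the definition of $\g$, the current of flavour $3$ on an edge oriented from $v$ to
$v'$ is $\frac12(s_{v'}-s_v)\mu_u^1\mu_u^2\cdot iP^1$, where $u$ is a face adjacent to the edge. As in
\cite{KC}, the string $\mu^1_u\mu^2_u$ reverses $\e^1,\e^2$ along a dual path ending at $u$. Either
adjacent face may be used, because $s_v\ne s_{v'}$ forces $\e^1=-\e^2$ and $w$ is symmetric. The other
flavours are analogous. Deforming a path across an insertion produces only a sign, given by the parity of
that insertion. This description is symmetric.

A current can be moved to a fixed corner of its rectangle at the price of an even local spin
function supported in the rectangle. Such a function commutes with the other insertions. So the phase due to the
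$P^a$ and to the choice of paths is the same for all the terms of the polynomials. If all currents have flavour
$3$, the factors $iP^1$ cancel in pairs, and $s$ is insensitive to the paths.
\end{proof}

We say that we use the \emph{rotated picture} when we exchange $x$ and $t$ by this lemma.

\begin{lemma}\label{gd}
Let $G_1,\dots,G_m$ be of the form $G_k=\sum_zg_k(z)I^{c_k}(z)$, with disjoint supports. Then
$\|[G_1\cdots G_m]\|\le\prod_kC\|g_k\|_2$ and $\|[G_1^2]\|\le C\|g_1\|_2^2$. Moreover, for real $g$ on
the edges,
$$\EE\exp\sum_eg(e)\,dh(e)\le e^{C\|g\|_2^2}.$$
\end{lemma}

\begin{proof}
Replace each $R_x$ in a slab by $e^{-gq/2}R_xe^{gq/2}$, where $q$ is $q_{2x}$ or its analogue of another
flavour, and $g=g(x,t)$. The operator $R_x^{-1/2}[R_x,q]R_x^{-1/2}$ is anti-Hermitian. So for real $g$,
$$\|R_x^{-1/2}e^{-gq/2}R_xe^{gq/2}R_x^{-1/2}\|\le e^{Cg^2}.$$
The modified slab therefore has norm at most $e^{C\|g\|_2^2}$. In each row, imaginary parts of $g$ are
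removed by conjugating with successive rotations of the pairs $\{2x+1,2x+2\}$. These commute with $V_h$ and only rotate
the flavours. So the bound holds for complex $g$, and Cauchy's estimate gives the first claims.
For flavour $3$ the modification inserts $\exp\sum g\,dh$ on vertical edges. Horizontal edges follow from
Lemma \ref{rot} and the Schwarz inequality.
\end{proof}

\section{The stiffness}\label{s3}

\subsection{The flow of the stiffness}

Let $\varrho$ be the joint spectral measure of $S_0^3\O$. By Lemma \ref{gd}, the horizontal and vertical
increments of $h$ have bounded spectral densities. Hence $\varrho=\varrho_p(dE)\,dp/2\pi$, with no mass
at $E=0$. Put $\hat p=2\sin\frac p2$, $\hat E=2\sinh\frac E2$ and $\nu_p=2\hat p^{-2}\sinh E\,\varrho_p$.
Let $D(p,k)$ be the sum of the two densities, where $k$ is dual to $t$. By \eqref{cons},
\begin{equation}\label{D}
D(p,k)=\int\frac{\hat p^2+\hat k^2}{\hat E^2+\hat k^2}\,\nu_p(dE).
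\end{equation}
This function is bounded, even in each variable, and symmetric. Statements about it hold almost everywhere.

Fix a small $p_0$. For $0<p\le p_0$, Lemma \ref{cone} gives $\hat E\ge(1-Cp^2)\hat p$. So the
integrand is either increasing in $k\in[0,\pi]$ or lies in $[1,1+Cp^2]$. Using this twice, together with the
symmetry, we get
\begin{equation}\label{mono}
D(p,k)\le\big(1+C(p'^2+k'^2)\big)D(p',k'),\qquad 0<p\le p'\le p_0,\quad 0<k\le k'\le p_0 .
\end{equation}
Let $D_j$ be the mean of $D$ over $[2^{-j},2^{1-j}]^2$. By \eqref{mono}, $D_\infty=\lim_jD_j$ exists and
is the limit of $D$ at the origin. From \eqref{D} we also have
\begin{equation}\label{tail}
\nu_p\{\hat E\le k\}\le CD(p,k)\quad(p\le k\le p_0),\qquad\int\frac{\nu_p(dE)}{1+\hat E^2}\le C .
\end{equation}

We call a sequence $(\b_n,\ell_n,d_n)$ \emph{massless} if two conditions hold. First,
$D(p,k)\le Cd_n(1+\ell|p|+\ell|k|)^{1/2}$. Second, for every Schwartz function $u$, the spectral measure of
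$d_n^{-1/2}S^c(u)\O$, with $E$ and $p$ multiplied by $\ell$, converges weakly to
\begin{equation}\label{shell}
\tfrac12|p|\,|\hat u(p)|^2\,\delta_{|p|}(dE)\,dp/2\pi .
\end{equation}

\begin{proposition}\label{alt}
If $D_\infty(\b_c)>0$, then $(\b_c,2^n,D_\infty)$ is massless. In any case, either there is a massless
sequence with $\b_n\to\b_c$, or there are $C,\delta>0$ such that
\begin{equation}\label{loc}
\varrho_p\big((0,\infty)\big)\le C|p|^{1+\delta}\qquad\text{whenever }|\b-\b_c|\le\delta .
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $D_j(\b)\le C2^{-\delta j}$ near $\b_c$, with $\delta\le\frac12$. Summing \eqref{tail}
over dyadic ranges of $\hat E\ge p/2$ gives \eqref{loc}.

Otherwise, for each $n$ there are $\b_n$ within $1/n$ of $\b_c$ and a smallest $J=J_n$ such that
$D_J(\b_n)>2^{n-J/n}$. Since $D$ is bounded, $J\ge n^2/2$ for large $n$. Put $d_n=D_J(\b_n)$ and
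$\ell=2^{J-\lfloor\sqrt n\rfloor}$. Then $d_n\ge\ell^{-1/n}$, and $D_j\le2^{(J-j)/n}d_n$ for $j\le J$.
With \eqref{mono}, this gives the required bound on $D$. It also gives $D(p/\ell,k/\ell)/d_n\to1$ for
$p,k>0$. Both facts are immediate for the sequence $(\b_c,2^n,D_\infty)$.

Consider $\nu_{p/\ell}/d_n$ as a measure in the variable $y=\ell\hat E$. By \eqref{tail}, it gives mass at most
$C(1+k)^{1/2}$ to $[0,k]$ for $p\le k\le p_0\ell$, and the range $\hat E>p_0$ is negligible. So every limit point
$\nu$ satisfies $\int(y^2+k^2)^{-1}d\nu=(p^2+k^2)^{-1}$ for all $k$, which forces $\nu=\delta_p$. The same bounds
show that $\ell\varrho_{p/\ell}/d_n$ converges weakly to $\frac p2\delta_p$, with mass at most $Cp(1+p)^{1/2}$.
Dominated convergence gives \eqref{shell}.
\end{proof}

\subsection{The bound at weak coupling}

We prove Theorem \ref{two}(a). Let $\b=\b_c=\b_0+O(\l)$. We may assume $D_\infty>0$.

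\emph{A local upper bound.} Let $M$ be a self-adjoint quadratic polynomial in the $\g$'s that commutes with
$\sum_xS^3_x$. For real $F\in C_c^\infty$, put $\nabla F(x)=F(\frac{x+1}\ell)-F(\frac x\ell)$ and
$$G=S^3(F)+\sum_x\nabla F(x)\t^x(M).$$
By \eqref{cons}, $\a^{-1}(G)-G=\sum_x\nabla F(x)\t^x(K)$, where $K$ has finite support and commutes with
$\sum_xS_x^3$. Let $\delta$ be the commutator with $\sum_x(xS_x^3+\t^xM)$, and $d=\delta(K)$. Then
$$\ell\av{G\O,(T^{-1}-T)G\O}=\ell\,\o\big([G,\a^{-1}(G)]\big)\longrightarrow\o(d)\|F'\|_2^2 .$$
The Fourier transform of $\nabla F$ is bounded and tends to zero pointwise. Hence $G\O-S^3(F)\O\to0$.
By \eqref{shell}, the limit above is at least $2\hh(S^3(F)\O)=D_\infty\|F'\|_2^2$. Thus
\begin{equation}\label{Dd}
D_\infty\le\o(d).
\end{equation}
By truncation, \eqref{Dd} extends to $M$ with exponentially decaying coefficients. In that case $d$ is a norm
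convergent series, smooth in $(\b,\l)$. Write $d=d^{(0)}+d^{(1)}+O(\l^2)$, where $d^{(1)}$ is linear in $(\b-\b_0,\l)$.

\emph{The choice of $M$.} Let $c_{x,1}=\frac12(\g^1_{2x+1}+i\g^2_{2x+1})$ and
$c_{x,2}=\frac i2(\g^1_{2x+2}+i\g^2_{2x+2})$, so that $S_x^3=c_x^*c_x-1$. Let $\ps_1,\ps_2,\ps_3$ be the
Pauli matrices acting on the second index. At $(\b_0,0)$ we have $\a_0(c^*(f))=c^*(\mathsf tf)$, where
$$\mathsf t(p)=e^{\b_0\ps_1}e^{-2\b_0(\ps_1\cos p+\ps_2\sin p)}e^{\b_0\ps_1}=e^{\xi(p)n(p)},\qquad\sinh\tfrac\xi2=\sin\tfrac p2,$$
$$n(p)=\frac{\sqrt2\,\ps_1\sin\frac p2-\ps_2\cos\frac p2}{(1+\sin^2\frac p2)^{1/2}}=\ps_1\cos\phi(p)+\ps_2\sin\phi(p).$$
In the same basis, $\a_0$ acts by $\mathsf t$ on the linear fields $\g^a(f)$ of each colour. The projection on the
larger eigenvalue is $\Pi(p)=\frac12(1+n(p))$, $0<p<2\pi$.

The function $\phi'$ is analytic and $2\pi$-periodic. Choose $M$ so that $\sum_x\t^xM$ is the second
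quantization of $-\frac12\phi'\ps_3$. Then $\delta$ corresponds to $i\dpr_p-\frac12\phi'\ps_3$, which commutes
with $n(p)$. Therefore $\mathcal K=\sum_x\t^xK^{(0)}$ corresponds to $i\xi'n$, and $\sum_x\t^xd^{(0)}$ to $-\xi''n$. In
the free critical state $\o_0$,
$$\o_0(d^{(0)})=-\int_0^{2\pi}\xi''(p)\frac{dp}{2\pi}=\frac1\pi .$$

\emph{Replacing $\o$ by $\o_0$.} For $f$ in the range of $\Pi$, write
$\|\g^a(f)\O\|^2=\int\mathsf n(p)|\hat f(p)|^2dp$. The operators $(\a-\a_0)(\g_j^a)$ have odd degree, bounded
range and norm $O(\l)$. By anticommutation, $\|(\a-\a_0)\g^a(f)\|\le C\l\|f\|_2$. The inequality $T\le1$,
localized in $p$, now gives $(e^{|\xi|}-1)\mathsf n\le C\l\sqrt{\mathsf n}$. That is,
$\mathsf n\le C\min(1,\l^2/\xi^2)$.

The Fock state $\o_0$ is characterized by $\mathsf n=0$. So $\o\to\o_0$ weakly, and
$\o(d^{(1)})=\o_0(d^{(1)})+o(\l)$. Since $|\xi''|\le C|\xi|$, we also get
$|\o(d^{(0)})-\frac1\pi|\le C\int|\xi|\,\mathsf n\,dp=o(\l)$.

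\emph{The first order term.} To first order, $T=T_0(1+\sum_x\t^xv)$ with
$$v=\tfrac12v_h+\tfrac12\a_0^{-1}(v_h)+V_h^{-1/2}v_vV_h^{1/2}.$$
Here $v_h$ is $(\b-\b_0)\sum_a\e^a+\b_0\l\sum_{a<b}\e^a\e^b$ evaluated at $\e^a=b_1^a$, and $v_v$ is the
same polynomial at $\e^a=\sqrt2-b_0^a$. Up to differences of translates,
$d^{(1)}=\delta^2(v)+\delta([\mathcal K,v])$.

Let $\o_\theta=\o_0\circ e^{-i\theta\delta}$. For the fermions $c$, this is the quasi-free state with covariance
$\frac12(1+n(p))$, $\theta<p<\theta+2\pi$. The other colours are unchanged. It is invariant under $\a_0$, and
$\o_\theta([\mathcal K,v])=0$. Hence $\o_0(d^{(1)})=-\dpr_\theta^2\o_\theta(v)|_{\theta=0}$.

Conjugation by $V_v^{1/2}V_h^{1/2}$ turns $T_0$ into its shift by one Majorana site. It does the same to the
covariance of $\o_\theta$, which at each $p$ is a spectral projection of $\mathsf t(p)$. So in the last
term of $v$ we may drop the conjugation and replace $b_0^a$ by $b_1^a$. This gives
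$$\o_\theta(v)=\text{const}+2\b_0\l\sum_{a<b}\o_\theta\big((b_1^a-2^{-1/2})(b_1^b-2^{-1/2})\big).$$
Write $\int_\theta^{\theta+2\pi}n\,dp/2\pi=u_1\ps_1+u_2\ps_2$. Then $u_1=2^{-1/2}+O(\theta^2)$ and
$u_2=\theta/\pi+O(\theta^3)$. By Wick's rule only the pair $(1,2)$ contributes, and it contributes
$(u_1-2^{-1/2})^2+u_2^2$. Therefore $\o_0(d^{(1)})=-4\b_0\l/\pi^2$, and \eqref{Dd} proves
Theorem \ref{two}(a). \qed

\section{A continuous transition has positive stiffness}\label{s4}

In this section and the next we assume that $\mathcal P$ is differentiable at $\b_c$. We take
$\b_n\to\b_c$ and write $D_\infty=D_\infty(\b_c)$.

\subsection{A sum rule for the low energy vectors}

\begin{lemma}\label{uniq}
Let $\Phi,\Phi'$ be vectors with $(1-T)\Phi_n\to0$ and $(1-T)\Phi'_n\to0$. For every even local $A$,
$$\lim_n\av{\Phi_n',A\Phi_n}=\av{F_A}_{\b_c}\av{\Phi',\Phi}.$$
\end{lemma}

\begin{proof}
By polarization take $\Phi'=\Phi$, of norm one. Approximate $\Phi_n$ by a vector in a wide strip, that is, by a
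function of a row of spins. The matrix $T_L^s$ has nonnegative entries and $\av{\Phi_n,T_L^s\Phi_n}\to1$. By the
Schwarz inequality, replacing $\Phi_n$ by $|\Phi_n|$ changes $\av{\Phi_n,[G]\Phi_n}$ by $o(1)$, for every local spin
function $G$. The limit is therefore a Gibbs state at $\b_c$. It is invariant under time translations. By
Lemma \ref{cone}, $(U^4-1)\Phi_n\to0$, so it is also periodic in space.

Since $\mathcal P$ is differentiable, this state has the same mean energy as the $+$ state. Each term of the
energy is maximal in the $+$ state, so the two states agree on all $\e^a_e$. Now use \eqref{leb}.
\end{proof}

Consider the vectors $[G]\O$, where $G=G_n$ is a polynomial in the increments of $h$, $\EE|G|^2$ is bounded, and
$G$ is supported in $\ell$ times a fixed compact subset of $\{t>0\}$. We call the vectors in their closure
\emph{tame}. Let $H_\ell=\ell(1-T)$.

\begin{proposition}\label{sum}
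Let $F$ be a real Schwartz function and $S=S^c(F)$. Let $\Phi$ be tame, with $SH_\ell^k\Phi$ bounded for each
$k\ge0$. Then
$$2\hh(S\Phi)-2\Re\av{S\Phi,SH_\ell\Phi}\le D_\infty\|F'\|_2^2\|\Phi\|^2 .$$
\end{proposition}

\begin{proof}
Fix $r\in4\mathbb N$. Let $Y=S_{2r}-2S_r+S_0$, where $S_t$ is $S$ placed at the lattice time $t$. By \eqref{cons},
$$Y=-\sum_x\nabla F(x-1)A_x,\qquad A_x=\sum_{r\le t<2r}I^c(x,t)-\sum_{0\le t<r}I^c(x,t).$$
Let $\chi_r$ be $(2r)^{-1}$ times the sum over $x$ of the correlation of $A_0$ and $A_x$ at $\b_c$.
We claim that, for tame vectors,
\begin{equation}\label{Y}
\lim_n\frac\ell{2r}\av{\Phi',[Y^2]\Phi}=\chi_r\|F'\|_2^2\av{\Phi',\Phi}.
\end{equation}

By Lemma \ref{gd}, the operator on the left has norm at most $C\|F'\|_2^2$. So we may take $F\in C_c^\infty$,
$\Phi=[G]\O$ and $\Phi'=[G']\O$, with $G,G'$ of definite parity. By the analyticity in \eqref{an}, it suffices to treat the
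case in which $G'$ is translated far to the left and $G$ far to the right.

Pass to the rotated picture. There $G$ and $G'$ create bounded vectors, at a macroscopic time distance from all the
$A_x$. Each $A_x$ becomes an equal time operator $U^rBU^{-r}-B$, with $\|B\|\le r$. By \eqref{an}, the correlation
containing $A_x$ and $A_{x'}$ is at most $C(r)(1+|x-x'|)^{-2}$. For fixed $x-x'$, the product $A_xA_{x'}$ is even
and local, so Lemma \ref{uniq} applies. Dominated convergence gives \eqref{Y}.

Next we expand $T^r=(1-H_\ell/\ell)^r$ wherever it acts directly on $\Phi$. With $u=S\Phi$ and $u'=SH_\ell\Phi$,
$$\frac\ell{2r}\av{\Phi,[Y^2]\Phi}=\frac\ell r\av{u,(1-T^r)(3-T^r)u}-\Re\av{u,(6-4T^r)u'}+o(1).$$
The left side is bounded, so $(1-T^r)u\to0$. Hence the limit is at least $2\hh(u)-2\Re\av{u,u'}$.

Finally, $\chi_r$ is the limit as $p\to0$ of an average over $k$ of $D(p,k)\hat k^2/(\hat p^2+\hat k^2)$. The
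averaging density concentrates at $k=0$ as $r\to\infty$. Thus $\limsup_r\chi_r\le D_\infty$.
\end{proof}

\subsection{Vanishing stiffness implies localization}

\begin{proposition}\label{zero}
If $D_\infty=0$, then \eqref{loc} holds.
\end{proposition}

\begin{proof}
Otherwise there is a massless sequence. Put $\Psi^c(u)=d_n^{-1/2}S^c(u)\O$. Let $\Lambda$ be the spectral
projection on $\{\ell E\le3,\ 1\le\ell p\le2\}$. Let $\mathcal V$ be the space of the vectors $\Lambda\Psi^3(u)$ with
$\hat u\in C_c^\infty((1,2))$. By \eqref{shell}, $\Lambda$ does not change these vectors in the limit, and $H_\ell$
acts on $\mathcal V$ with norm at most $2$. They are tame: approximate $u$ by a compactly supported function, smear in
time, and use the bound on $D$.

Let $F$ be real with $\hat F$ supported in $20\le|p|\le23$, and let $S=S^c(F)$. By Lemma \ref{cone}, $\ell E\ge17$ on the
range of $S\Lambda$. By \eqref{cons} and Lemma \ref{gd}, $\|T^\ell S-ST^\ell\|\le C$. Therefore
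$$\|S\Lambda\|\le e^3\|ST^\ell\Lambda\|\le e^{-14}\|S\Lambda\|+Ce^3 ,$$
and $S\Lambda$ is bounded. Proposition \ref{sum} now gives $17\|S\Phi\|\le\|SH_\ell\Phi\|$ for $\Phi\in\mathcal V$.
The norm $\mathsf a$ of $S$ on $\mathcal V$ thus satisfies $17\mathsf a\le2\mathsf a$. So $S$ vanishes on $\mathcal V$. By linearity
this also holds for complex $F$.

Take $\varphi\ne0$ with $\hat\varphi\in C_c^\infty((-\frac1{10},\frac1{10}))$. Let $g=e^{22ix}\varphi$ and
$g'=e^{-20.5ix}\varphi$. The commutation relations give
$$i\Psi^3(gg')=S^1(g)\Psi^2(g')-S^2(g')\Psi^1(g).$$
Take the scalar product with $\Lambda\Psi^3(gg')\in\mathcal V$. The right side tends to zero and the left side does
not. This is a contradiction.
\end{proof}

\subsection{The order parameter of a localized height function}

\begin{proposition}\label{pos}
$D_\infty>0$.
\end{proposition}

\begin{proof}
Otherwise \eqref{loc} holds. Then the variables
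$$\eta^{(R)}_x=h(x,0)-\frac1R\sum_{y=1}^Rh(x+y,0)$$
converge in $L^2$ to limits $\eta_x$, uniformly for $\b$ near $\b_c$, and $\eta_y-\eta_0=h(y,0)-h(0,0)$.
Put $\zeta(\b)=\EE\cos2\pi\eta_0$. A local function of the $q_j$ that is invariant under $q\to-q$ is an even local
operator, because $q_jq_{j+1}=-b_j^1b_j^2$. Lemma \ref{uniq}, with $\Phi=\O$, therefore shows that $\zeta$ is continuous at
$\b_c$. We show that it jumps.

Let $\b<\b_c$. If $\s_A$ is odd precisely in the colours $1$ and $2$, then
$\av{\s_A}\av{\s_A\s_0^1\s_0^2}\le\av{\s^1_0\s^2_0}\le m=0$, so $\av{\s_A}=0$. With $s_x=Z_x^1Z_x^2$ we have
$s_0s_y=(-1)^{\eta_y-\eta_0}$. Hence
$$s_0s_y\cos\pi\eta_0\cos\pi\eta_y=\cos^2\pi\eta_0 .$$
Replace $\eta$ by $\eta^{(R)}$ on the left, with an error that is small uniformly in $y$. By mixing, the expectation then tends to
$\o(s_0\cos\pi\eta_0^{(R)})^2=0$ as $y\to\infty$. So $\cos\pi\eta_0=0$ almost surely, and $\zeta=-1$.

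Let $\b>\b_c$. Put $\eta'=\eta_0+q_1/2$ and $\eta''=\eta_y-q_{2y}/2$. Then
$\prod_{0<x<y}X_x^1X_x^2=(-1)^{\eta''-\eta'}$, and so
$$\cos\pi\eta'\cos\pi\eta''\prod_{0<x<y}X_x^1X_x^2=\sin^2\pi\eta_0 .$$
Let $\Sigma$ be the left side with $\eta^{(R)}$ in place of $\eta$, and let $\bar Z=y^{-1}\sum_{0<x<y}Z_x^1$. The anticommutator
of $\Sigma$ and $\bar Z$ has norm $O(R/y)$. By mixing, $(\bar Z-m)\O\to0$. Since $m>0$, it follows that
$\o(\Sigma)\to0$. So $\sin\pi\eta_0=0$ almost surely, and $\zeta=1$.
\end{proof}

\section{The scaling limit of the currents}\label{s5}

It remains to exclude $0<D_\infty<1/\pi$. We assume this, fix $\b=\b_c$, and put
$\kappa=2\pi D_\infty\in(0,2)$. In this section lengths are measured in units of $\ell$, and correlations are understood
in the limit.

\subsection{The free field and harmonicity}

\begin{lemma}\label{gff}
The function $h$ converges, with all moments, to the Gaussian free field with covariance $D_\infty(-\Delta)^{-1}$.
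\end{lemma}

\begin{proof}
Let $S_t(F)$ be $S^3(F)$ at time $t$. By Lemma \ref{gd}, the increment $S_t(F)-S_s(F)$ is sub-Gaussian with
variance parameter $C|t-s|\|F'\|_2^2$. The average of $S_t(F)$ over a unit time interval is sub-Gaussian with parameter
$C\|F\|_2^2$. The limit is thus a continuous stationary process, defined for $F\in H^1$. Polynomials $G$ in the smeared
currents $I^3(f)$ at negative times are dense among the functions of its past.

By \eqref{shell}, $\EE[G\,S_t(F)]=\EE[G\,S_0(e^{-t|p|}F)]$ for $t\ge0$. Hence
$M_t(F)=S_t(F)+\int_0^tS_s(|p|F)\,ds$ is a continuous martingale.

Let $\Phi$ be the vector created by the mirror image of such a polynomial. By H\"older's inequality it satisfies the
hypotheses of Proposition \ref{sum}. As $t\downarrow0$, the quadratic form
$t^{-1}\av{\Phi,[(S_t(F)-S_0(F))^2]\Phi}$ converges to the left side of the inequality stated there. By
\eqref{shell}, that inequality is an equality for $\Phi=\O$. So $\O$ lies in the kernel of the nonnegative form given by the
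difference of the two sides. This means that
$$\EE\big[G\,(S_t(F)-S_0(F))^2\big]=tD_\infty\|F'\|_2^2\,\EE G+o(t).$$
Therefore $M_t(F)^2-tD_\infty\|F'\|_2^2$ is a martingale. By L\'evy's theorem, the $M(F)$ are jointly
Gaussian Brownian motions. Finally $S_t(F)=\int_{-\infty}^tdM_s(e^{-(t-s)|p|}F)$, which identifies the field.
\end{proof}

Let $Q=[-3,-1]\times[-3,-1]$ and $Q'=[1,3]\times[-3,-1]$. Let $O,O'$ be odd increasing functions, bounded by
$1$, of the spins $\s^3$ in $Q$ and $Q'$. Alternatively, let both be such functions of the dual spins $\mu^3$. They may
depend on $n$, and will be chosen at the end.

\begin{lemma}\label{harm}
The correlations $u^{c_1\dots c_m}=\av{I^{c_1}(z_1)\cdots I^{c_m}(z_m)}$ are harmonic in each variable at distinct
points. They are bounded by $\prod_jC/r_j$, where $r_j$ is the distance from $z_j$ to the other points. The correlations
$\EE[OO'\dpr h(z_1)\cdots\dpr h(z_m)]$ are holomorphic at distinct points outside $Q\cup Q'$.
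\end{lemma}

\begin{proof}
Smear the fields in small disjoint squares. The correlations are then bounded, by Lemma \ref{gd} in the first case and
by H\"older's inequality in the second. The same is true of the vector created by any group of insertions, in either picture,
since its squared norm is a correlation of the same type.

Let one insertion be $A=I^c(\Delta f)$, or $A=h(\Delta f)$. By Lemma \ref{gff}, it is uncorrelated with its mirror images. So
it creates the zero vector, in both pictures. The correlation therefore vanishes whenever a horizontal or vertical line separates
$A$ from all the other insertions.

In general, the two lines running just along opposite sides of $A$ cut no insertion, for one of the two directions. Say
that these lines are horizontal. Translate the group above $A$ and the group below $A$ far to the left. By \eqref{an}, it suffices to
prove the vanishing in this situation. Now $A$ is alone in its columns. In the rotated picture, translate the groups to
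its left and to its right far downward. Then $A$ is separated from the rest by a horizontal line.

This proves harmonicity. The pointwise bound follows from Lemma \ref{gd} and the mean value property.
\end{proof}

\subsection{The current algebra}

Let $J^c(z)$ be the $su(2)$ currents at level $\kappa$, in the vacuum module. Their correlations are the rational
functions that vanish at infinity and have the singularities
$$J^a(z)J^b(w)\sim\frac{\kappa\,\delta_{ab}}{2(z-w)^2}+\frac{i\epsilon_{abc}J^c(w)}{z-w}.$$
Let $\bar J$ be an independent antiholomorphic copy, and $J^\pm=J^1\pm iJ^2$. We use two standard facts. First,
\begin{equation}\label{norm}
\av{J^-(w)^mJ^+(z)^m}=m!\,\kappa(\kappa-1)\cdots(\kappa-m+1)\,(z-w)^{-2m}.
\end{equation}
Second, at $\kappa=1$ the Frenkel--Kac construction \cite{FK} gives, inside all correlations,
\begin{equation}\label{FK}
J^1(z)J^1(w)+J^2(z)J^2(w)=(z-w)^{-2}:\!\cosh\Big(2\int_w^zJ^3\Big)\!: .
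\end{equation}

\begin{proposition}\label{km}
The $u^{c_1\dots c_m}$ are the correlations of $\pm(J+\bar J)/2\pi$, for one choice of the sign. Moreover, $\kappa=1$.
\end{proposition}

\begin{proof}
By Lemma \ref{harm}, $u$ vanishes as $z_1\to\infty$. With $y=z_1-z_j$, its singular part at $z_j$ has the form
$$C_j\log|y|+A_jy^{-2}+B_jy^{-1}+A_j'\bar y^{-2}+B_j'\bar y^{-1}.$$

Take $F\in C_c^\infty$ constant near each $x_j$, $j\ge2$. Move $S^{c_1}(F)$ from the far past to the far future, using
\eqref{cons}. The end terms vanish, since $T^tS^{c_1}(F)\O\to0$. Each insertion that is crossed contributes its commutator with the
total charge. Hence $\int u\,dt_1$, with a symmetric cutoff, is piecewise constant in $x_1$. Its jump at $x_j$ is
$\pm i\epsilon_{c_1c_jc}u_{j\to c}$, where $u_{j\to c}$ is the correlation with $z_1$ removed and $c_j$ replaced by $c$. On the other
hand, the singular parts give
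$$\int u\,dt_1=\pi\sum_jC_j|x_1-x_j|+\pi\sum_j(B_j+B'_j)\operatorname{sgn}(x_1-x_j).$$
Therefore $C_j=0$ and $2\pi(B_j+B_j')=\pm i\epsilon_{c_1c_jc}u_{j\to c}$.

Apply the Laplacian in $z_j$ to the singular part. This shows that $A_j,B_j$ are holomorphic in $z_j$ and that $A'_j,B_j'$ are
antiholomorphic. By the bound on $u$, $B_j$ and $B_j'$ vanish as $z_j\to\infty$. So their sum determines both.

To find $A_j$ and $A'_j$, we may by analyticity take $z_j$ much later than the other points. Then they are determined by the vector
$[I^{c_1}(z_1)I^{c_j}(z_j)]\O$. For equal flavours, Lemma \ref{gff} shows that its singular part is
$\frac{D_\infty}{4\pi}(y^{-2}+\bar y^{-2})\O$. The leading coefficients are symmetric in the two flavours and covariant under
$SO(3)$. So they vanish for different flavours.

These rules determine $u$ by induction on $m$. The correlations of $\pm(J+\bar J)/2\pi$ obey the same rules, which proves the first claim.

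The field $I$ is odd under time reflection. Apply $\dpr_z$ to each field, and integrate back from infinity within the half-plane
$t>0$. This produces vectors whose scalar products are correlations of $J$, with $J^c(z)^*=-J^c(\bar z)$. Take $w=\bar z$
in \eqref{norm}. Positivity gives $\kappa(\kappa-1)\ge0$ and $\kappa(\kappa-1)(\kappa-2)\ge0$. Since $0<\kappa<2$, we get $\kappa=1$.
\end{proof}

\subsection{The monodromy around a spin}

The left side of \eqref{FK} changes sign when $z$ goes around $O$. The right side is a function of $h$, and we shall see that
it cannot change sign.

\begin{proposition}\label{mon}
$\lim_n\av{OO'}_{\b_c}=0$.
\end{proposition}

\begin{proof}
In the joint limit law, let $W=\EE[OO'\mid h]$. Then $W\le1$. By Lemma \ref{height} and the FKG inequality, $W\ge0$.

The kernels $N_m=\EE[W:\!\dpr h(z_1)\cdots\dpr h(z_m)\!:]$ have $L^2$ norm at most $C^m\sqrt{m!}$. By Lemma \ref{harm} they are
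holomorphic outside $Q\cup Q'$ and off the diagonals. Being square integrable, they extend across the diagonals. For a path
$\Gamma$ from $w$ to $z$ that avoids $Q\cup Q'$, put
$$V(\Gamma)=\sum_{m\ \mathrm{even}}\frac{(4\pi i)^m}{m!}\int_{\Gamma^m}N_m\,dz_1\cdots dz_m .$$
The series converges, and it is holomorphic in the endpoints. For the constant path it equals $\EE W$.

Let $\Gamma$ be a loop. We may average over nearby homotopic loops in each variable. Since $\oint dh=0$, the average $\mathcal X$ of
$4\pi i\oint\dpr h\,dz$ is a \emph{real} Gaussian variable. Hence
\begin{equation}\label{V}
V(\Gamma)=e^{-\EE\mathcal X^2/2}\,\EE[W\cosh\mathcal X]\ge0 .
\end{equation}

Now let $\Theta^c=\dpr_xI^c=\dpr_tS^c$, and consider the order-disorder correlation
$$\mathcal G(z,w)=\sum_{c=1,2}\av{OO'\,\Theta^c(z)\Theta^c(w)},$$
with $w$ smeared near $4+i$. Let $z$ start in the half-plane $t>0$, pass between $Q$ and $Q'$, then below $Q$, and return on
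the left of $Q$. This changes the sign of $\mathcal G$. Indeed, $\Theta^1$ and $\Theta^2$ contain one factor $\s^3\mu^3$, and $O$ is odd.

We check that $\mathcal G$ is bounded and harmonic in $z$ along the way. Lemma \ref{gd} bounds the operator of a smeared
$\Theta^c$ in both pictures. The operators $[O],[O'],[OO']$ have norm at most $1$. This is because $T_L$ has nonnegative entries
in the spin basis, and also in the basis in which $X^3$ replaces $Z^3$. For $t>-1$ and for $t<-3$, the point $z$ shares no row with the
squares. For $|x|<1$ and for $x<-3$, the four insertions occupy different columns. So the smeared correlation is bounded.

For $t>-1$, harmonicity follows from Lemma \ref{harm}, applied to the vector created by the two currents. For $t<-3$ or
$x<-3$, a line separates $z$ from the rest. For $|x|<1$, translate the groups on the left and on the right of $z$ far upward, as
in the proof of Lemma \ref{harm}.

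When $z$ and $w$ lie in $t>0$, Proposition \ref{km} makes \eqref{FK} an identity between vectors, with $J^3=\pm2\pi i\,\dpr h$.
Taking the scalar product with the vector created by $OO'$, we get
$$4\pi^2\,\dpr_z\dpr_w\mathcal G(z,w)=\dpr_z^2\dpr_w^2\big[(z-w)^{-2}V(\Gamma)\big],$$
where $\Gamma$ is the segment from $w$ to $z$. Continue both sides analytically along the loop, and compare the leading poles at $z=w$.
The result is $V(\text{loop})=-\EE W$. By \eqref{V}, $\EE W=0$.
\end{proof}

\subsection{Crossing estimates and conclusion of the proof}

We finally choose $O$ and $O'$ so as to contradict Proposition \ref{mon}. We use a random cluster representation, as in \cite{PV}.

Up to a constant, $w(\e)$ is the mean of $e^{K\sum_a\e^a}$, where $K$ is Gaussian with mean $\b$ and variance $\b\l$. Hence
$$w(\e)\propto\sum_{B\subset\{1,\dots,N\}}c_{|B|}\prod_{a\in B}\mathbf 1_{\e^a=1},\qquad
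c_k=\mathrm E\big[e^{-NK}(e^{2K}-1)^k\big].$$
For small $\l$, the $c_k$ are positive. They are also log-convex, since
$$\frac{c_{k+1}c_{k-1}}{c_k^2}=1+\frac{4\b\l}{(1-e^{-2\b})^2}+O(\l^2).$$
Summing over the spins gives $N$ coupled bond configurations with wired boundary conditions. Their weight is
$\prod_ec_{|B_e|}$ times a factor $2$ for each cluster of each colour. This weight satisfies the FKG lattice condition. So the
configuration of colour $3$ is positively associated, and its infinite volume limit has all the lattice symmetries. The same holds for its planar
dual. The correlations of $\s^3$ are those of independent signs on the clusters, with $+$ on the boundary cluster. The correlations of
$\mu^3$ are those of independent signs on the dual clusters.

We use the following theorem of K\"ohler-Schindler and Tassion \cite{KT}. For every $\rho\ge1$ there is an increasing homeomorphism
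$\psi_\rho$ of $[0,1]$ with this property. Take any positively associated bond percolation on $\ZZ^2$ that is invariant under the lattice
symmetries. If a rectangle of aspect ratio $\rho$ is crossed the short way with probability $\mathsf p$, then it is crossed the long way with
probability at least $\psi_\rho(\mathsf p)$.

By planar duality, at each scale either the configuration of colour $3$ or its dual crosses a rectangle of aspect ratio $2$ the short way with probability at
least $1/2$. Use $\s^3$ in the first case and $\mu^3$ in the second. In the chosen configuration, let $\mathcal E$ be the event that
$[-3,3]\times[-3,-1]$ is crossed horizontally and that $Q$ and $Q'$ are crossed vertically. By \cite{KT} and positive association, its probability is
at least some $c>0$, independent of $n$.

Let $O=1$ if $Q$ is crossed in both directions by paths of $+$ spins. Let $O=-1$ if it is so crossed by $-$ spins, and $O=0$
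otherwise. Define $O'$ in the same way. These functions are odd and increasing. On $\mathcal E$ we have $OO'=1$. Given any bond
configuration, the mean of $OO'$ is nonnegative, by Harris' inequality for the signs of the clusters. Hence
$\av{OO'}_{\b_c}\ge c$, which contradicts Proposition \ref{mon}.

Together with Proposition \ref{pos}, this proves Theorem \ref{two}(b). For small $\l>0$, part (a) gives $D_\infty(\b_c)<1/\pi$. So
$\mathcal P$ is not differentiable at $\b_c$. Its one-sided derivatives are the mean values of $-H$ per site in
$\av\cdot_{\b_c}$ and in $\lim_{\b\uparrow\b_c}\av\cdot_\b$. By \eqref{leb} and symmetry, these two states differ on every $\e_e^a$.
This proves Theorem \ref{main}. \qed

\end{document}
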